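\documentclass[12pt]{article}
\usepackage[cm]{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\spl}{\operatorname{split}}
\newcommand{\Blk}{\operatorname{Blk}}
\newcommand{\Net}{\operatorname{Net}}
\newcommand{\Base}{\operatorname{Base}}

\begin{document}

\title{Point Location in Three-Dimensional Convex Subdivisions\\
in $O(\log n)$ Time and $O(n\,\mathrm{polylog}\,n)$ Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $S$ be a convex subdivision of three-dimensional space with $n$ facets and arbitrary real coordinates. We show that $S$ has a point location structure with optimal $O(\log n)$ worst-case query time and $O(n\,\mathrm{polylog}\,n)$ storage. The best query time known for near-linear storage was $O(\log^2 n)$, due to Preparata and Tamassia~\cite{PT92} and to Goodrich and Tamassia~\cite{GT98}. The structure is a directed acyclic graph, each of whose nodes compares the query point with a plane. This answers a long-standing question~\cite[Problem~13]{MO01}, up to the polylogarithmic factor in the storage. The proof rests on a new property of tetrahedralizations: the vertical decomposition of a subset of the triangles, which may have quadratic size, can be made sparse by adding a few more triangles. As applications, we obtain logarithmic-time queries in three-dimensional Voronoi diagrams and in four-dimensional convex polytopes, with storage near-linear in their complexity.
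\end{abstract}

\section{Introduction}

\paragraph{Point location.}
A \emph{convex subdivision} of $\R^d$ is a finite collection of closed convex polyhedra that cover $\R^d$, any two of which meet in a common (possibly empty) face. The point location problem is to preprocess such a subdivision so that a polyhedron containing a query point can be found quickly. In the plane, linear storage and logarithmic query time were achieved by Lipton and Tarjan~\cite{LT80}, and then by simpler methods in~\cite{Kir83,EGS86,ST86}.

\paragraph{Three dimensions.}
Whether the same bounds hold in $\R^3$ is Problem~13 in the list of Mitchell and O'Rourke~\cite{MO01}, which grew into The Open Problems Project. Chazelle~\cite{Cha85} obtained linear storage and $O(\log^2 n)$ query time when the vertical order of the polyhedra is acyclic. For general convex subdivisions with $n$ facets, Preparata and Tamassia~\cite{PT92} sweep space by a plane and keep a persistent point location structure for the cross section. This gives $O(n\log^2 n)$ storage and $O(\log^2 n)$ query time. Goodrich and Tamassia~\cite{GT98} reduced the storage to $O(n\log n)$, with the same query time.

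Logarithmic query time has required either much more storage or special inputs. The structure of Tan, Hirata and Inagaki~\cite{THI90} stores all crossings between the projected edges, and there may be $\Theta(n^2)$ of them. Chan, Nekrich, Rahul and Tsakalidis~\cite{CNRT18} achieve linear storage and logarithmic query time for axis-parallel boxes.

\paragraph{Fractional cascading.}
In the plane, the second logarithmic factor can be removed by fractional cascading~\cite{CG86,EGS86}, which merges a sample of one sorted list into another. In a sweep of $\R^3$ the elements of the lists move, and two lists may slide past each other, so that their merged order changes quadratically many times. What is needed is thus a two-dimensional form of fractional cascading. Chazelle and Liu~\cite{CL04} proved that this requires nearly quadratic storage on a pointer machine in general. Positive results are known for axis-parallel subdivisions~\cite{AC20}, for line arrangements~\cite{CZ22}, and for lower envelopes of planes~\cite{ANS25}. None of them applies to the subdivisions that arise here.

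\subsection{Our results}

A \emph{search graph} is a rooted directed acyclic graph in which each internal node stores a plane and has two successors, one for each side of the plane. A query follows a path from the root, and the sink that it reaches holds the answer. The \emph{depth} is the length of the longest path. We prove (Theorem~\ref{thm:main}) that every convex subdivision of $\R^3$ with $n$ facets has a search graph for point location with
\[
  \text{depth } O(\log n) \qquad\text{and}\qquad \text{size } O(n\log^{c} n),
\]
where $c$ is an absolute constant. There is no assumption on the precision or spread of the coordinates, on the shapes of the polyhedra, or on their vertical order. The proof gives $c=28$, which we have not tried to optimize. We do not obtain strictly linear storage, and that part of the question in~\cite{MO01} remains open.

\paragraph{Sketch of our technique.}
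We refine the subdivision into tetrahedra, and build a tree of slabs orthogonal to the $x$-axis, with degree about $\log n$. In each slab we \emph{mark} some of the triangles that span it, and decompose the slab vertically with respect to the marks. The marks of a slab include a sample of the marks of its parent. A query starts at a leaf and climbs the tree, at a cost of $O(\log\log n)$ per level.

The difficulty is that the vertical decomposition of $m$ disjoint triangles can have size $\Theta(m^2)$, as in Chazelle's polyhedron~\cite{Cha84}. Here, however, the space between the marks is filled by tetrahedra. Suppose that two marked edges cross in projection, and walk vertically from one to the other. Some tetrahedron on the way has two edges whose projected slopes lie on opposite sides of a given intermediate slope. This restricts the geometry severely. Once we have marked the facets of a small set of exceptional tetrahedra, the walk must meet a triangle that covers a \emph{canonical region} containing the crossing, and each edge has only $O(\log^4 n)$ canonical regions. Marking a few of these covering triangles, the \emph{blockers}, hides all but polylogarithmically many crossings per edge.

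Stopping vertical walls by inserting extra objects is similar in spirit to Chazelle's hive graph~\cite{Cha86}, and passing samples between nodes is the basic idea of fractional cascading~\cite{CG86}. To make the number of exceptional tetrahedra independent of the coordinates, we use Cohen's least-element lists~\cite{Coh97}.

\paragraph{Paper organization.}
Section~\ref{sec:block} proves the existence of blockers. Section~\ref{sec:search} uses them to build the search graph. Section~\ref{sec:app} gives the applications.

\section{Blocking the crossings in a slab}\label{sec:block}

The goal of this section is Theorem~\ref{thm:block}, which is the only geometric fact about tetrahedralizations that the data structure needs.

\subsection{Preliminaries}

Let $\T$ be a simplicial complex whose union is a tetrahedron $\Omega$, and which has at most $n$ tetrahedra, where $n\ge100$. A triangle of $\T$ is \emph{inner} if it is not contained in $\partial\Omega$. The $z$-direction is \emph{vertical}, and all projections are onto the $xy$-plane. After a generic linear change of coordinates, no triangle is vertical and no edge is orthogonal to the $x$-axis. Moreover, every vertical line meets the union of the edges in at most two points, and only finitely many vertical lines meet it in two points. We identify an edge $e$ with the linear function $e(x)$ whose graph contains its projection, and write $e'$ for its slope.

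A \emph{slab} $\sigma$ is an open interval of the $x$-axis. We use the same symbol for the points of $\R^2$ or $\R^3$ with $x$-coordinate in this interval. A simplex that meets $\sigma$ is \emph{short} if it has a vertex in $\sigma$, and \emph{long} otherwise. Exactly two edges of a long triangle meet $\sigma$. Both are long, and within $\sigma$ the triangle projects to the region between them. When the slab is fixed, the \emph{edges} of a long triangle are these two edges.

A \emph{crossing} is a pair of long edges whose projections meet at a point of $\sigma$. Given a set $M$ of long triangles, a crossing is \emph{clear} for $M$ if the open vertical segment between the two edges lies in the union of the long tetrahedra and meets no triangle of $M$.

When discussing one slab, we translate and scale the $x$-axis so that $\sigma=(0,1)$.

\subsection{Construction}

\subsubsection{Links and records.}

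A \emph{link} $f$ is a pair of edges of one tetrahedron that have different slopes. There are at most $15n$ links. The \emph{apex} $(x_f,y_f)$ of $f$ is the intersection point of its two lines in the plane. Let $\Delta_f>0$ be the difference of the two slopes, and let $m_f$ be the average of the two linear functions. The link \emph{straddles} a number $s$ if $s$ lies strictly between its slopes. We measure the distance of a point from the apex by
\[
  \|(x,y)\|_f=\max\Bigl\{\,|x-x_f|,\ \frac{|y-m_f(x)|}{\Delta_f}\Bigr\}.
\]
This quantity is unchanged if a linear function of $x$ is subtracted from all $y$-coordinates. If the $x$-axis is scaled, it scales by the same factor.

Assign distinct priorities to the apices. An apex $a$ is a \emph{record} of $f$ if it has the highest priority among the apices $b$ with $\|b\|_f\le\|a\|_f$. Thus the highest-priority apex in any ball $\{\|\cdot\|_f\le\rho\}$ is a record of $f$. For a random priority order, the $i$th nearest apex is a record with probability at most $1/i$ (as in~\cite{Coh97}). We can therefore fix an order for which the links have $O(n\log n)$ records in total.

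\subsubsection{A measure on the $x$-axis.}

Put $N=n^6$. Let $\mu$ be the sum of the following unit masses:
\begin{enumerate}
\item[(i)] for every tetrahedron, an atom at the $x$-coordinate of each of its vertices;
\item[(ii)] for every link $f$, an atom at $x_f$;
\item[(iii)] for every link $f$, every record $a$ of $f$ with $r=\|a\|_f>0$, and every integer $i$ with $1/N\le 2^i\le 4N$, the uniform distribution on $[x_f-2^ir,\,x_f+2^ir]$.
\end{enumerate}
The total mass of $\mu$ is $\Lambda=O(n\log^2 n)$. By (i), at most $\mu(\sigma)$ tetrahedra are short in a slab $\sigma$.

\subsubsection{Bad tetrahedra.}

Fix a slab $\sigma=(0,1)$ for the rest of this section. From now on we consider only links that consist of two long edges of a long tetrahedron. (The set of apices and their priorities remain the global ones.) If $x_f\notin\sigma$, let $\tau_f\ge0$ be the distance from $x_f$ to $\sigma$. Call such a link \emph{critical} if it has a record $a$ with
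\[
   \tau_f/N<\|a\|_f<N(\tau_f+1).
\]
We claim that
\begin{equation}\label{eq:crit}
   \sum_{f\text{ critical}}\frac1{\tau_f+1}\le 8\mu(\sigma).
\end{equation}
Indeed, put $r=\|a\|_f$. There is a $t\in(\tau_f,\tau_f+1)$ with $r/N<t<Nr$. One of the distributions in (iii) has $2t\le 2^ir<4t$. Its density is at least $1/(8t)$, and its support meets $\sigma$ in length at least $\min\{1,t\}$. It thus contributes at least $1/(8(\tau_f+1))$ to $\mu(\sigma)$.

For every $h$ that is an integer power of two, let $C_h$ be the set of critical links with $\tau_f\ge1$ and $\Delta_f\tau_f\le16h$. We choose a grid of slopes $G_h=\xi_h+h\mathbb Z$ such that
\begin{enumerate}
\item[(G1)] the slope of every long edge is at distance at least $4h/n^2$ from $G_h$, and
\item[(G2)] at most $2\sum_{f\in C_h}\Delta_f/h$ links of $C_h$ straddle a point of $G_h$.
\end{enumerate}
For a uniformly random shift $\xi_h\in[0,h)$, (G1) fails with probability at most $6n\cdot 8/n^2<1/2$. By Markov's inequality, (G2) fails with probability at most $1/2$. Hence such a grid exists.

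A link $f$ is \emph{bad} if one of the following holds:
\begin{enumerate}
\item[(B1)] $x_f\in\sigma$;
\item[(B2)] $f$ is critical and $\tau_f<1$;
\item[(B3)] for some $h$, the link $f$ belongs to $C_h$ and straddles a point of $G_h$.
\end{enumerate}
A long tetrahedron is \emph{bad} if it has a bad link.

\begin{lemma}\label{lem:bad}
There are $O(\mu(\sigma))$ bad tetrahedra.
\end{lemma}

\begin{proof}
Here, as in the definition of $\mu$, a pair of edges counts as a separate link for each tetrahedron containing it. It therefore suffices to count the bad links. Those of type (B1) are counted by the atoms (ii), and those of type (B2) by~\eqref{eq:crit}. By (G2), the number of links of type (B3) is at most
\[
  2\sum_{f\text{ critical},\ \tau_f\ge1}\ \ \sum_{h\ge\Delta_f\tau_f/16}\frac{\Delta_f}{h}
  \ \le \sum_{f\text{ critical},\ \tau_f\ge1}\frac{64}{\tau_f},
\]
which is $O(\mu(\sigma))$ by~\eqref{eq:crit}.
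\end{proof}

\subsection{Analysis}

\subsubsection{Frames and their centers.}

A \emph{frame} is a triple $(p,\delta,s)$. Here $p$ is a linear function, $\delta>0$, and $s$ is a point of $G_h$ with $|s-p'|\le\delta$, where $h$ is the power of two in $(\delta/4,\delta/2]$. When working in a frame we subtract $p(x)$ from all $y$-coordinates, and $p'$ from all slopes, including $s$. Thus $p\equiv0$ and $|s|\le\delta$. By (G1), every long edge $e$ satisfies
\begin{equation}\label{eq:margin}
   |e'-s|\ge\delta/n^2 .
\end{equation}
The \emph{tube} and the \emph{box} of the frame are
\[
  U=\{0<x<1,\ |y|\le\delta\},\qquad B=\{|x|\le n^3,\ |y|\le n^3\delta\}.
\]
If $B$ contains an apex, the \emph{center} $A=(x_A,y_A)$ is the apex of highest priority in $B$. It depends only on $p$ and $\delta$.

A link is \emph{dangerous} if it is not bad, it straddles $s$, and both of its lines meet $U$. The next lemma says that, seen from the slab, all dangerous links emanate from the center. We use the coordinate $Y=y-sx$, and write $Y_f$ and $Y_A$ for its values at the apex of $f$ and at $A$.

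\begin{lemma}\label{lem:center}
If $f$ is dangerous, then the center exists, $|x_A|\le 2n^2+2$, and
\[
   |x_A-x_f|\le \tau_f/N,\qquad |Y_A-Y_f|\le 2\Delta_f\tau_f/N .
\]
\end{lemma}

\begin{proof}
Since $f$ is not bad, $x_f\notin\sigma$. Put $t_f=|x-x_f|$. Within $\sigma$ the two lines of $f$ are
\begin{equation}\label{eq:lines}
   Y=Y_f+\lambda_+t_f\qquad\text{and}\qquad Y=Y_f-\lambda_-t_f,
\end{equation}
where $\lambda_++\lambda_-=\Delta_f$, and $\lambda_\pm\ge\delta/n^2$ by~\eqref{eq:margin}. On $U$ we have $|Y|\le2\delta$ and $t_f>\tau_f$. Both lines meet $U$, so $Y_f+\lambda_+\tau_f\le2\delta$ and $Y_f-\lambda_-\tau_f\ge-2\delta$. Hence
\[
   |Y_f|\le2\delta,\qquad \Delta_f\tau_f\le4\delta<16h,\qquad \tau_f\le2n^2 .
\]
If $f$ were critical it would be bad, by (B2) or (B3). So $f$ is not critical.

The bounds above place the apex of $f$ in $B$. The slope of $m_f$ differs from $s$ by at most $\Delta_f/2$, and $\delta\le n^2\Delta_f/2$. Therefore every $(x,y)\in B$ satisfies $|x-x_f|\le2n^3$ and
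\[
   |y-m_f(x)|\le 2n^3\delta+2n^3(\delta+\Delta_f/2)\le 3n^5\Delta_f .
\]
That is, $B$ lies in the ball $\{\|\cdot\|_f\le3n^5\}$. Let $a$ be the apex of highest priority in this ball. It is a record of $f$ with $\|a\|_f<N$. Since $f$ is not critical, $\|a\|_f\le\tau_f/N$. Consequently
\[
  |x_a-x_f|\le\tau_f/N\le1,\qquad |Y_a-Y_f|\le 2\Delta_f\tau_f/N\le\delta .
\]
Thus $|x_a|\le2n^2+2$ and $|Y_a|\le3\delta$, which gives $a\in B$. It follows that $a=A$.
\end{proof}

\subsubsection{Safe regions.}

A convex set $R\subseteq U$ is \emph{safe} for the frame if no dangerous link has both of its lines meeting $R$. If there are no dangerous links, then $U$ itself is safe.

Suppose that there is a dangerous link. By Lemma~\ref{lem:center}, $x_A\notin\sigma$. Let $\tau$ be the distance from $x_A$ to $\sigma$, and put
\[
   t=|x-x_A|,\qquad v=Y-Y_A .
\]
Both $t$ and $v$ are linear on $\sigma$, and $t>\tau$ there. For $\theta\ge0$, define the convex sets
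\[
   R^{\pm}(\theta)=\bigl\{(x,y)\in U \mid \theta\tau/4\le\pm v\le 9(\theta+\delta)t\bigr\}.
\]

\begin{lemma}\label{lem:safe}
If $\tau=0$, then $U\cap\{v\ge0\}$ and $U\cap\{v\le0\}$ are safe. If $\tau>0$, then $R^+(\theta)$ and $R^-(\theta)$ are safe for every $\theta\ge0$.
\end{lemma}

\begin{proof}
Let $f$ be dangerous. By Lemma~\ref{lem:center}, $\tau_f/2\le\tau\le2\tau_f$, and $t\le2t_f$ on $\sigma$. By~\eqref{eq:lines}, the lines of $f$ are $v=\eta+\lambda_+t_f$ and $v=\eta-\lambda_-t_f$, where $\eta=Y_f-Y_A$ satisfies $|\eta|\le2\Delta_f\tau_f/N$.

If $\tau=0$ then $\eta=0$. Within $\sigma$, one line has $v>0$ and the other has $v<0$, which proves the first claim.

Let $\tau>0$. By symmetry it suffices to consider $R^+(\theta)$. Suppose that the lower line meets it. Then $\eta\ge\lambda_-\tau_f+\theta\tau_f/8>0$, and so
\[
   2\Delta_f/N\ \ge\ \lambda_-+\theta/8\ \ge\ (\theta+\delta)/n^2 .
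\]
In particular $\lambda_-\le\Delta_f/2$, so $\lambda_+\ge\Delta_f/2\ge n^4(\theta+\delta)/4$. Along the upper line we then have
\[
   v>\lambda_+t/2\ge n^4(\theta+\delta)t/8>9(\theta+\delta)t
\]
throughout $\sigma$. Hence the upper line misses $R^+(\theta)$.
\end{proof}

We need some conditions that place a point in one of these regions.

\begin{lemma}\label{lem:fit}
Consider a frame that has a dangerous link and $\tau>0$. Let $q\in U$ lie on a line $u$ with $|u'|\le\delta$. Put $d=|u(x_A)-y_A|$ and $t=t(q)$. Say that $\theta$ \emph{fits} if $q$ lies in one of the four regions $R^\pm(0)$, $R^\pm(\theta)$.
\begin{enumerate}
\item[(a)] If $d\le4\delta t$, then $0$ fits.
\item[(b)] If $\theta\tau\le2d$ and $d\le6\theta t$, then $\theta$ fits.
\item[(c)] If $|y_A|\ge2|u(x_A)|$, then $|y_A|/\tau$ fits.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $v(q)=u(x_A)-y_A+(u'-s)(x_q-x_A)$, so $|v(q)|$ differs from $d$ by at most $2\delta t$. In case (a) this gives $|v(q)|\le6\delta t$, as required. In case (b) we may assume that $d>4\delta t$, and then
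\[
   \theta\tau/4\le d/2\le|v(q)|\le3d/2\le9\theta t .
\]
In case (c) we have $|y_A|/2\le d\le3|y_A|/2$. Since $t>\tau$, part (b) applies with $\theta=|y_A|/\tau$.
\end{proof}

\subsubsection{Canonical regions.}

We now choose a frame and a safe region for every crossing, so that each edge sees few different choices. We use the usual device from range trees. Store a finite set $Z\subset\R$ at the leaves of a balanced search tree, and give each internal node a value strictly between the leaves of its two subtrees. For $a,b\in Z$, let $\spl(a,b)$ be the value at their lowest common ancestor. It lies between $a$ and $b$, strictly so if $a\ne b$. If either argument is fixed, it takes $O(\log|Z|)$ values.

Below, the arguments have the form $g_1(u)$ and $g_2(w)$, where $u$ and $w$ are long edges, and the functions $g_1,g_2$ depend only on the results of earlier splits. The set $Z$ always consists of the values of $g_1$ and $g_2$ on all long edges, so $|Z|=O(n)$.

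\begin{lemma}\label{lem:canon}
One can assign to every crossing $\{u,w\}$ a frame $(p,\delta,s)$ and a safe region $R(u,w)$ of that frame, such that
\begin{enumerate}
\item[(a)] $s$ lies strictly between $u'$ and $w'$, and $R(u,w)$ contains the crossing point, and
\item[(b)] for every long edge $e$, the set $\RR(e)$ of regions assigned to the crossings of $e$ has size $O(\log^4n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $q$ be the crossing point. Define $p$ by $p(0)=\spl(u(0),w(0))$ and $p(1)=\spl(u(1),w(1))$, and subtract it from all $y$-coordinates. Now $u$ and $w$ have opposite signs at $0$ and at $1$, and each of them changes sign in $\sigma$. Their slopes are therefore nonzero and have opposite signs, and $u(x)$ and $w(x)$ have opposite signs for every $x\notin\sigma$. Name the edges so that $|u'|\le|w'|$.

Each $\delta\in[|u'|,|w'|]$ defines a frame, in which $s$ is the first nonzero grid slope on the side of $w'$. Since $|s|\le\delta/2$, this slope lies strictly between $u'$ and $w'$. Since $|u(x)|\le|u'|\le\delta$ on $\sigma$, the point $q$ lies in the tube. Call the frame \emph{easy} if it has no dangerous link or if $\tau=0$. In an easy frame, the tube or one of its two halves is a safe region containing $q$.

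Start with the frame for $\delta_1=\spl(|u'|,|w'|)$. If it is easy, we are done. Otherwise, let $A$, $\tau$, $d$ and $t$ be as in Lemma~\ref{lem:fit}.

\smallskip
\emph{Case 1: $d/\tau\ge|w'|$.} If $|y_A|\ge2|u(x_A)|$, then $|y_A|/\tau$ fits by Lemma~\ref{lem:fit}(c). Otherwise, put $\theta=\spl(d/\tau,|w'|)$. Then $\theta\tau\le d$. As $u(x_A)$ and $w(x_A)$ have opposite signs, we also have
\[
  d\le3|u(x_A)|\le3|u(x_A)-w(x_A)|=3|u'-w'|\,t\le6|w'|\,t\le6\theta t .
\]
So $\theta$ fits by Lemma~\ref{lem:fit}(b).

\smallskip
\emph{Case 2: $d/\tau<|w'|$.} Pass to the frame for
\[
  \delta_2=\spl\bigl(\max\{\delta_1,d/\tau\},\,|w'|\bigr)\in[\delta_1,|w'|].
\]
If it is easy, we are done. Otherwise, let $A_2=(x_2,y_2)$ be its center. If $A_2=A$, then $d\le\delta_2\tau\le\delta_2t$, and $0$ fits by Lemma~\ref{lem:fit}(a). If $A_2\ne A$, then $A_2$ lies outside the first box, because the second box contains the first. The two boxes have the same $x$-range, so $|y_2|>n^3\delta_1$. On the other hand, Lemma~\ref{lem:center} gives
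\[
  |u(x_2)|\le\delta_1(|x_2|+1)\le(2n^2+3)\delta_1 .
\]
Thus Lemma~\ref{lem:fit}(c) applies in the second frame.

\smallskip
In all cases we get a region containing $q$, which is safe by Lemma~\ref{lem:safe}. This region is determined by the results of at most four splits, namely $p(0)$, $p(1)$, $\delta_1$, and one of $\theta$ and $\delta_2$, together with $O(1)$ further choices (signs and cases). Fix one edge of the crossing, in either role. Each split then has $O(\log n)$ possible results, given the earlier ones. This proves (b).
\end{proof}

A long inner triangle \emph{covers} a set $R\subseteq\sigma$ in the plane if $R$ lies in the interior of its projection. A crossing is \emph{ordinary} unless its two edges belong to a common bad tetrahedron.

\begin{lemma}\label{lem:cover}
Let $M$ contain all long inner facets of the bad tetrahedra, and let $\{u,w\}$ be an ordinary crossing that is clear for $M$. Then the open vertical segment between $u$ and $w$ meets a triangle that covers $R(u,w)$.
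\end{lemma}

\begin{proof}
Put $R=R(u,w)$, and work in its frame. By general position, the segment passes through long tetrahedra $T_0,\dots,T_m$, and goes from $T_{i-1}$ to $T_i$ through the relative interior of their common facet $\varphi_i$. Here $u$ is an edge of $T_0$ and $w$ is an edge of $T_m$. No $T_i$ is bad. For $m=0$ this holds because the crossing is ordinary, and for $m\ge1$ because no $\varphi_i$ belongs to $M$.

Suppose that no $\varphi_i$ covers $R$. The set $R$ is convex and contains the crossing point, which is interior to the projection of $\varphi_i$. So $R$ meets the projection of an edge $e_i$ of $\varphi_i$. Put $e_0=u$ and $e_{m+1}=w$. All these edges meet $R$ in projection, and both $e_i$ and $e_{i+1}$ are long edges of $T_i$. The slopes of $e_0$ and $e_{m+1}$ lie on opposite sides of $s$, and no slope equals $s$. Hence some pair $\{e_i,e_{i+1}\}$ is a link that straddles $s$. This link is dangerous, and both of its lines meet $R$. This is impossible, since $R$ is safe.
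\end{proof}

\subsection{The result}

\begin{theorem}\label{thm:block}
Let $\sigma$ be a slab, $F$ a set of long inner triangles, and $L$ a positive integer. There is a set $\Blk_\sigma(F)$ of at most $c_0|F|\log^4n/L$ long inner triangles, where $c_0$ is an absolute constant, with the following property. If $M$ contains $\Blk_\sigma(F)$ and all long inner facets of the $O(\mu(\sigma))$ bad tetrahedra, then every long edge forms $O(L\log^4n)$ ordinary crossings with edges of $F$ that are clear for $M$.
\end{theorem}

\begin{proof}
For a region $R$, let $E_R$ be the set of edges $e$ of $F$ with $R\in\RR(e)$. Since $R$ is convex, the triangles that cover $R$ are linearly ordered over $R$. They cut $R\times\R$ into \emph{layers}. If $R\in\RR(e)$, then the portion of $e$ over $R$ is nonempty and connected, and it meets the relative interior of no triangle. It therefore lies in a single layer.

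Sort $E_R$ by layer. For every $L$th edge in this order, select the covering triangles immediately above and below its layer, if they exist. Let $\Blk_\sigma(F)$ consist of the triangles selected for all $R$. Its size is at most $\sum_R2|E_R|/L$, and the size bound follows from Lemma~\ref{lem:canon}(b).

Fix a long edge $w$ and a region $R\in\RR(w)$. Consider the edges $u$ of $F$ that form an ordinary clear crossing with $w$ and have $R(u,w)=R$. By Lemma~\ref{lem:cover}, none of them lies in the layer of $w$. Suppose that $L$ of them lie in higher layers, and let $u$ be a highest one. The edges of $E_R$ whose layers are above that of $w$, but not above that of $u$, occupy at least $L$ consecutive positions in the sorted order. The triangle below the layer of one of them was therefore selected. It separates $w$ from $u$ over $R$, so their crossing is not clear, a contradiction. The same argument applies to the lower layers. Thus each of the $O(\log^4n)$ regions in $\RR(w)$ accounts for fewer than $2L$ crossings.
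\end{proof}

\section{Construction of the search graph}\label{sec:search}

We first build a search graph for $\T$, and treat general subdivisions at the end. For now we assume that the query point $q$ lies in $\Omega$ and avoids the finitely many planes that occur in the construction.

\subsection{The tree of slabs}

The $x$-coordinates of the corners of $\Omega$ define three slabs. We treat each of them separately, as the root of a tree. Put $k=\lceil\log n\rceil$, and let $J=O(\log n/\log\log n)$ be the least integer with $k^J>\Lambda$.

A node at depth $j$ is a slab $\sigma$ with $\mu(\sigma)\le\Lambda/k^j$. If $j<J$, we remove at most $k-1$ quantile points from $\sigma$, so that each remaining open interval has mass at most $\Lambda/k^{j+1}$. These intervals are the children of $\sigma$. There are at most $k^j\le k\Lambda$ nodes at depth $j$. A leaf has mass less than $1$, so it has no short tetrahedra. We denote the parent of $\sigma$ by $\hat\sigma$. A simplex that is long in $\hat\sigma$ is also long in $\sigma$.

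For the root, let $\Base(\sigma)$ be the set of all long inner triangles. For any other node, let $\Base(\sigma)$ consist of the inner triangles that are long in $\sigma$ and are facets of a tetrahedron that is bad in $\sigma$ or short in $\hat\sigma$. By Lemma~\ref{lem:bad} and the definition of $\mu$, we have $|\Base(\sigma)|=O(k\Lambda/k^j)$ at depth $j$.

\subsection{Choosing the marks}

A \emph{prism} is an open region lying over a triangle of the $xy$-plane and between two non-vertical planes. Blockers and samples have edges of their own, which must be blocked and sampled in turn. The next lemma shows that this process converges.

\begin{lemma}\label{lem:marks}
One can choose for every node $\sigma$ a set $M_\sigma$ of long inner triangles, such that the following hold, where $j$ is the depth of $\sigma$.
\begin{enumerate}
\item[(M1)] $\Base(\sigma)\subseteq M_\sigma$, and $|M_\sigma|=O(\Lambda\log^2n/k^j)$.
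\item[(M2)] If a triangle of $M_\sigma$ is long in $\hat\sigma$, then it belongs to $M_{\hat\sigma}$.
\item[(M3)] A prism that meets no triangle of $M_\sigma$ meets $O(\log^4n)$ triangles of $M_{\hat\sigma}$.
\item[(M4)] The edges of $M_\sigma$ form $O(\Lambda\log^{12}n/k^j)$ crossings that are clear for $M_\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use three operations.

\emph{Blocking.} Apply Theorem~\ref{thm:block} with a value $L=O(\log^5n)$ large enough to ensure that $|\Blk_\sigma(F)|\le|F|/(4(J+1))$.

\emph{Sampling.} Consider the range space on triangles in which a range consists of the triangles that meet a prism. It has bounded VC-dimension, since incidence is a semi-algebraic relation of constant complexity. By the $\eps$-net theorem~\cite{HW87}, any set $F$ of triangles of $\T$ has a subset $\Net(F)$ of size $O(|F|\log n/\kappa)$, such that every prism meeting more than $\kappa$ members of $F$ meets a member of $\Net(F)$. If $|F|\le\kappa$, we take $\Net(F)=\emptyset$. Choose $\kappa=O(\log^3n)$ large enough to ensure that $|\Net(F)|\le|F|/(4k(J+1))$.

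\emph{Lifting.} Given a set $F_\sigma$ of long triangles for every node, let $F^\uparrow_\sigma$ consist of the triangles that are long in $\sigma$ and belong to $F_\rho$ for some node $\rho$ in the subtree of $\sigma$, including $\sigma$ itself. The lifted family satisfies (M2). Say that a family has \emph{weight} at most $\nu$ if each of its sets at depth $j$ has size at most $\nu/k^j$, for every $j$. A node at depth $j$ has at most $k^{i-j}$ descendants at depth $i$, so lifting multiplies the weight by at most $J+1$.

Let $F^0$ be the lift of the family $\Base$. Its weight is $O(Jk\Lambda)=O(\Lambda\log^2n)$. For $i\ge0$, let $F^{i+1}$ be the lift of the family
\[
   \sigma\ \longmapsto\ \Blk_\sigma(F^i_\sigma)\cup\Net(F^i_{\hat\sigma}),
\]
where the second term is omitted at the root. If $F^i$ has weight at most $\nu$, then this family has weight at most $\nu/(2(J+1))$, so $F^{i+1}$ has weight at most $\nu/2$. After $O(\log n)$ rounds the weight is below $1$, and all sets are empty.

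Put $M_\sigma=\bigcup_iF^i_\sigma$. Properties (M1) and (M2) are immediate. For every $i$, the set $M_\sigma$ contains $\Net(F^i_{\hat\sigma})$. A prism that avoids $M_\sigma$ therefore meets at most $\kappa$ triangles of each $F^i_{\hat\sigma}$, which gives (M3).

For every $i$, the set $M_\sigma$ also contains $\Blk_\sigma(F^i_\sigma)$. By Theorem~\ref{thm:block}, each edge of $M_\sigma$ takes part in $O(L\log^5n)=O(\log^{10}n)$ ordinary clear crossings with edges of $M_\sigma$. Each of the $O(\Lambda/k^j)$ bad tetrahedra accounts for $O(1)$ other crossings. This gives (M4).
\end{proof}

\subsection{Decomposing a slab into prisms}

The \emph{marks} of $\sigma$ are the triangles of $M_\sigma$, together with the facets of $\Omega$ that meet $\sigma$. By the choice of the roots, these facets have no corner in $\sigma$.

For two marks $\varphi$ and $\psi$, consider the points of $\sigma$ that are interior to both projections, and over which $\varphi$ lies below $\psi$ with no mark in between. Each connected component $K$ of this set is the \emph{base} of a \emph{cell}, namely the open region over $K$ between $\varphi$ and $\psi$.

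Every base is a convex polygon. Indeed, the marks are convex and do not cross. So a third mark that lies between $\varphi$ and $\psi$ over one point does so wherever its projection meets the common interior of theirs. Its projection spans the slab, so it confines each component to a halfplane.

A cell is \emph{live} if it meets the interior of a long tetrahedron. It is \emph{terminal} if it is contained in a single tetrahedron.

\begin{lemma}\label{lem:cells}
\begin{enumerate}
\item[(a)] A live cell of $\sigma$ meets only tetrahedra that are long in $\sigma$. If it is not terminal, then $\sigma$ is not the root, and the cell meets only tetrahedra that are long in $\hat\sigma$.
\item[(b)] The bases of the live cells of all nodes have $O(n\log^{15}n)$ vertices in total.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) A cell is open and connected, and it meets no mark. If it met both a long and a short tetrahedron, it would meet a triangle shared by a long and a short tetrahedron. But every such triangle that meets $\sigma$ belongs to $\Base(\sigma)$. Next, suppose that a live cell meets a tetrahedron $T$, and that $\sigma$ is the root or $T$ is short in $\hat\sigma$. Then all inner facets of $T$ that meet $\sigma$ belong to $\Base(\sigma)$, so the cell lies in $T$.

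(b) Fix a node $\sigma$ at depth $j$. The cells that reach a bounding plane of $\sigma$ correspond to the trapezoids of a planar vertical decomposition of $O(|M_\sigma|+1)$ noncrossing segments, taken in a cross section close to that plane. Each has at most two base vertices on that side of the slab.

Any other base vertex is a point where the projections of two edges of marks cross. The closure of the cell contains the vertical segment between these two edges, so the pair yields a vertex of at most four cells, one in each quadrant. There are $O(|M_\sigma|+1)$ pairs that involve an edge of $\Omega$. For any other pair, if the cell is live, the segment lies in the union of the long tetrahedra by (a). It meets no mark, since such a mark would cut the cell. The pair is thus a clear crossing.

By (M1) and (M4), and since $k^j\le k\Lambda$, the node contributes $O(\Lambda\log^{12}n/k^j)$ vertices. Summing over all nodes gives $O(J\Lambda\log^{12}n)=O(n\log^{15}n)$.
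\end{proof}

We triangulate the base of each live cell in the manner of Dobkin and Kirkpatrick~\cite{DK90}, by repeatedly cutting off every other vertex. This takes $O(\log n)$ rounds. A line meets the interiors of at most two triangles from each round, and thus of $O(\log n)$ triangles of one base. The portions of the live cells over these triangles are the \emph{prisms of $\sigma$}. By Lemma~\ref{lem:cells}(b), there are $O(n\log^{15}n)$ prisms overall.

\subsection{From a slab to its parent}

\begin{lemma}\label{lem:step}
Let $\pi$ be a prism of a non-terminal live cell of $\sigma$. There is a search graph of size $O(\log^{13}n)$ and depth $O(\log\log n)$ that finds, for a query $q\in\pi$, the prism of $\hat\sigma$ containing $q$.
\end{lemma}

\begin{proof}
We first observe that the top mark of $\pi$ is also a mark of $\hat\sigma$. This is clear if it is a facet of $\Omega$. Otherwise, the tetrahedron immediately below it meets $\pi$, and is therefore long in $\hat\sigma$ by Lemma~\ref{lem:cells}(a). So the mark is long in $\hat\sigma$, and (M2) applies. The same holds for the bottom mark.

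Let $C$ be the set of triangles of $M_{\hat\sigma}$ that meet $\pi$. By (M3), $|C|=O(\log^4n)$. The search has three steps.

First, triangulate the arrangement of the projected edges of $C$ within the base of $\pi$. This yields $O(\log^8n)$ triangles. Find the triangle $D$ that contains the projection of $q$, using Kirkpatrick's structure~\cite{Kir83}. For a planar subdivision of size $m$, this structure is an acyclic graph of comparisons with lines, with size $O(m)$ and depth $O(\log m)$.

Second, the members of $C$ that lie over $D$ cut the portion of $\pi$ over $D$ into at most $|C|+1$ pieces. Find the piece containing $q$ by binary search. By the observation above, this piece is bounded by two marks of $\hat\sigma$ that are consecutive over all of $D$. It therefore lies in a single cell of $\hat\sigma$, and this cell is live by Lemma~\ref{lem:cells}(a). Let $K\supseteq D$ be its base.

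Third, $D$ meets only $O(\log n)$ triangles of $K$. Indeed, each side of $D$ crosses $O(\log n)$ of them. A triangle of $K$ that is contained in $D$ must equal $D$, since its vertices are extreme points of $K$. Another planar search, of size $O(\log n)$, thus finds the required prism.

Each step has depth $O(\log\log n)$, and the total size is $O(\log^8n\cdot\log^4n\cdot\log n)$.
\end{proof}

\subsection{Putting it all together}

\paragraph{Answering a query.}
We find the leaf $\sigma$ containing $q$ by binary search on the $x$-coordinate, with $O(\log n)$ comparisons. By (M1), the leaf has $O(\log^2n)$ marks, and all of its cells are live. We find the prism of $\sigma$ containing $q$ by the three steps of Lemma~\ref{lem:step}, with $\Omega\cap\sigma$ in place of $\pi$ and all marks of $\sigma$ in place of $C$. This takes size $O(\log^7n)$ for each of the $O(n\log^3n)$ leaves.

As long as the current prism belongs to a non-terminal cell, we use Lemma~\ref{lem:step} to move to the parent. By Lemma~\ref{lem:cells}(a), we reach a terminal cell at the root at the latest, and we report its tetrahedron. The graph of each prism is stored once and is shared by all paths leading to it. The depth is therefore
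\[
   O(\log n)+(J+1)\cdot O(\log\log n)=O(\log n),
\]
and the size is $O(n\log^{15}n\cdot\log^{13}n)=O(n\log^{28}n)$.

\paragraph{General subdivisions.}
Let $S$ be a convex subdivision of $\R^3$ with $n$ facets. Cut it by the three coordinate planes. On each orthant, the map $q\mapsto q/(1+\|q\|_1)$ is projective, and the closure of its image is a tetrahedron. The closures of the images of the polyhedra form a polyhedral complex in this tetrahedron. (At infinity this uses the fact that the recession cones of a complete polyhedral complex form a complex~\cite{BS11}.) A three-dimensional polytope with $m$ facets has $O(m)$ flags, so the barycentric subdivision of this complex has $O(n)$ tetrahedra. We apply the construction to each of the eight resulting tetrahedralizations. A comparison with a plane pulls back to a comparison with a plane.

Finally, if $q$ lies on the plane of a node, we send it to the side containing $q+(\eps,\eps^2,\eps^3)$, for an infinitesimal $\eps>0$. This side depends only on the node. The search then returns a closed polyhedron containing $q$, for every $q\in\R^3$. We have proved the following.

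\begin{theorem}\label{thm:main}
Every convex subdivision of $\R^3$ with $n$ facets has a search graph of depth $O(\log n)$ and size $O(n\log^{28}n)$ that returns, for any query point, a polyhedron of the subdivision containing it. In particular, point location takes $O(\log n)$ worst-case time with $O(n\,\mathrm{polylog}\,n)$ storage, on a real RAM or on a pointer machine with real arithmetic.
\end{theorem}

The depth is optimal. Two polyhedra share at most one facet, so there are $\Omega(\sqrt n)$ possible answers.

The proof is constructive. The priorities, grid shifts and nets can be drawn at random and checked. Only polynomially many grids are needed in each slab, because the candidates for $p$, $\delta_1$ and $\delta_2$ in Lemma~\ref{lem:canon} do not depend on the grids. The graph can thus be built in expected polynomial time on a real RAM with floor and logarithm. These two operations are not used by queries.

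\section{Applications}\label{sec:app}

\subsection{Voronoi diagrams and four-dimensional polytopes}

Voronoi diagrams and power diagrams in $\R^3$ are convex subdivisions. So is the intersection of the normal fan of a four-dimensional polytope with each of the eight hyperplanes $x_i=\pm1$. The facets of such an intersection correspond to edges of the polytope, and its polyhedra correspond to vertices. Theorem~\ref{thm:main} therefore gives the following.

\begin{corollary}
(a) If the Voronoi diagram or power diagram of a set of sites in $\R^3$ has $m$ facets, then exact nearest-site queries can be answered in $O(\log m)$ time with $O(m\,\mathrm{polylog}\,m)$ storage.

(b) For a convex polytope in $\R^4$ with $m$ edges, a vertex that is extreme in a query direction can be found within the same bounds.
\end{corollary}

\subsection{Nonconvex subdivisions}

The construction uses only the tetrahedralization $\T$, and the sinks of the search graph can be labeled arbitrarily. For a nonconvex subdivision, the storage is therefore governed by the size of its smallest tetrahedralization.

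\begin{corollary}
Suppose that a partition of a tetrahedron into polyhedral regions, not necessarily convex, is refined by a tetrahedralization with $m$ tetrahedra, possibly using Steiner points. Then it has a point location structure with $O(\log m)$ query time and $O(m\,\mathrm{polylog}\,m)$ storage.
\end{corollary}

\end{document}
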